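\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}{Lemma}[section]
\newtheorem{thms}{Theorem}[section]
\newtheorem{props}{Proposition}[section]
\newtheorem{cors}{Corollary}[section]

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rr}{\mathrm{rr}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\sa}{\mathrm{sa}}

\begin{document}

\title{Growth rank and real rank for $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the range of Toms' growth rank jointly with the real rank, and jointly with the stable rank, on the class of simple, separable, unital, nuclear, and infinite-dimensional $C^*$-algebras. Growth rank two is compatible with every value of either rank, while growth rank three or more forces both to be infinite. The main step is to prove that the tensor product of two algebras in this class absorbs the Jiang-Su algebra $\Z$ as soon as one of them has finite real rank.

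It follows that the growth rank is determined to within one by the real ranks of the tensor powers. We show that this is sharp for every finite growth rank: the last tensor power which fails to absorb $\Z$ can have any non-zero real rank.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Elliott's classification program applies to those simple nuclear $C^*$-algebras which are \emph{$\Z$-stable}, that is, which absorb the Jiang-Su algebra $\Z$ tensorially. Much less is known about the others. To organise them, Toms introduced in \cite{To} the \emph{growth rank} $\gr(A)$, the least $n$ for which $A^{\otimes n}$ is $\Z$-stable. His main theorem says that simple nuclear $C^*$-algebras realise every value in $\mathbb{N}\cup\{\infty\}$.

Toms also compared the growth rank with the real rank $\rr$ and the stable rank $\sr$. He observed that Villadsen's algebras of finite stable rank greater than one (\cite{V}) have growth rank two, and that his own examples of growth rank at least three have infinite real and stable rank. This leaves open whether the second observation describes one construction or a general law. Fu has recently settled the case of stable rank one (\cite{Fu}): if $A$ and $B$ are simple, separable, nuclear, and non-elementary, and $\sr(A)=1$, then $A\otimes B$ is $\Z$-stable. His theorem needs no units, and holds more generally when the Cuntz semigroup of $A$ is $m$-almost divisible for some $m$. In the other direction, An, Gong, and Liu have found a simple nuclear algebra of real rank zero and stable rank one which is not $\Z$-stable (\cite{AGL}).

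Let $\mathcal{S}$ denote the class of simple, separable, unital, nuclear, and infinite-dimensional $C^*$-algebras. We prove that if $A,B\in\mathcal{S}$ and $A$ has \emph{finite real rank}, then $A\otimes B$ is $\Z$-stable (Theorem \ref{main}). Since $\rr\leq 2\,\sr-1$, this covers every finite stable rank as well. We then strengthen Toms' range theorem to an exact description of the values which each of these ranks can take on the algebras in $\mathcal{S}$ of a given growth rank (Theorem \ref{range}):
\[
\begin{array}{c|c|c}
\gr & \rr & \sr\\ \hline
1 & 0,\ 1 & 1,\ \infty\\
2 & 0,1,2,\ldots,\infty & 1,2,3,\ldots,\infty\\
3,4,\ldots,\infty & \infty & \infty
\end{array}
\]
Moreover, if $2\leq\gr(A)=g<\infty$, then $A^{\otimes n}$ has infinite real rank for $1\leq n\leq g-2$, whereas $A^{\otimes(g-1)}$ can have any non-zero real rank.

The last step in the proof of Theorem \ref{main} follows the plan of \cite{Fu}. One finds approximately central order zero maps into $A$ whose defects are small in trace, and shows that these defects become small in the Cuntz semigroup of $A\otimes B$. As in \cite{Fu}, the maps come from a recent theorem of OpenAI on uniform property $\Gamma$ (\cite{O}). Fu reaches this step by way of divisibility, which he derives from cancellation and infima in the Cuntz semigroup. These tools are not available here. We work instead with the kernels of matrices over $A$, and use the real rank to put them in general position.

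The paper runs as follows. Section \ref{statement} states the tensor product theorem and the results we quote. Section \ref{zerosec} sets up a language for kernels, and section \ref{compsec} proves a comparison result for them. The real rank enters in section \ref{realsec}, and Theorem \ref{main} is proved in section \ref{tens}. Section \ref{rangesec} contains the examples and the range theorem.

\section{The growth rank and other ranks}\label{statement}

All tensor products are minimal. Recall that a unital $C^*$-algebra $A$ has $\sr(A)\leq s$ if the tuples $(b_1,\ldots,b_s)$ with $\sum b_i^*b_i$ invertible are dense in $A^s$ (\cite{Ri}), and $\rr(A)\leq s-1$ if the self-adjoint tuples of this kind are dense in $A_{\sa}^s$ (\cite{BP}). A $\Z$-stable member of $\mathcal{S}$ is either purely infinite, with real rank zero and infinite stable rank, or has stable rank one and real rank at most one (\cite{GJS}, \cite{R1}, \cite{R3}).

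For a rectangular matrix $x$ over $A$ we write $[x]$ for the Cuntz class of $x^*x$. Thus $[x]=[x^*]$, $[xy]\leq[x],[y]$, and $[x+y]\leq[x]+[y]$. The matrix obtained by stacking $x$ on top of $y$ also has class at most $[x]+[y]$. For $\tau$ in the tracial state space $\T(A)$ we put $d_\tau(x)=\lim_j\tau((x^*x)^{1/j})$, where $\tau$ is extended to matrices without normalisation.

\begin{dfs}[Hirshberg-Orovitz, \cite{HO}]
A unital $C^*$-algebra $D\neq\mathbb{C}$ is \emph{tracially $\Z$-absorbing} if, for every $n\in\mathbb{N}$, finite $F\subseteq D$, $\epsilon>0$, and non-zero $c\in D_+$, there is a completely positive contractive (c.p.c.) order zero map $\psi:\M_n\to D$ such that $[1-\psi(1)]\leq[c]$ and $\|\psi(x)a-a\psi(x)\|<\epsilon$ for all $a\in F$ and all $x$ of norm one.
\end{dfs}

\begin{thms}\label{main}
Let $A\in\mathcal{S}$ have finite real rank, and let $B$ be any simple, unital, and infinite-dimensional $C^*$-algebra. Then $A\otimes B$ is tracially $\Z$-absorbing. If $B\in\mathcal{S}$, then $A\otimes B$ is $\Z$-stable.
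\end{thms}

\begin{cors}\label{withinone}
Let $A\in\mathcal{S}$. Then $\gr(A)<\infty$ if and only if some tensor power of $A$ has finite real rank. If $A^{\otimes n}$ is the first such power, then
\[
n\leq\gr(A)\leq n+1.
\]
\end{cors}

\begin{proof}
A $\Z$-stable power has real rank at most one. Conversely, apply Theorem \ref{main} to $A^{\otimes n}$ and $A$.
\end{proof}

We will use the following known results.

\begin{enumerate}
\item[(F1)] (Glimm; see Proposition 3.10 of \cite{RR}.) If $D$ is simple, unital, and infinite-dimensional, $c\in D_+$ is non-zero, and $n\in\mathbb{N}$, then $n[c']\leq[c]$ for some non-zero $c'\in D_+$.

\item[(F2)] (Kirchberg's slice lemma; Lemma 4.1.9 of \cite{R1}.) If $c\in(A\otimes B)_+$ is non-zero, then $[a\otimes b]\leq[c]$ for some non-zero $a\in A_+$ and $b\in B_+$.

\item[(F3)] (Proposition 2.1 of \cite{OPR} together with \cite{H}; see Lemma 2.4 of \cite{Fu}.) Let $A\in\mathcal{S}$. If $\T(A)=\emptyset$, then there is $C\in\mathbb{N}$ with $N[1]\leq C[1]$ for all $N$. If $\T(A)\neq\emptyset$, and $x,y$ are positive matrices over $A$ with $d_\tau(x)<d_\tau(y)$ for all $\tau\in\T(A)$, then for each $\epsilon>0$ there is $k\geq1$ with $k[(x-\epsilon)_+]\leq k[y]$.

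\item[(F4)] Let $A\in\mathcal{S}$ with $\T(A)\neq\emptyset$, let $\omega$ be a free ultrafilter, and let
\[
A^\omega=\ell^\infty(A)\big/\big\{(a_m):\lim_{m\to\omega}\sup_{\tau}\tau(a_m^*a_m)=0\big\}.
\]
If $A^\omega$ has real rank zero, then for each $n$ there are c.p.c.\ order zero maps $\phi_m:\M_n\to A$ such that, for all $x\in\M_n$ and $a\in A$,
\[
\|\phi_m(x)a-a\phi_m(x)\|\to0,\qquad \sup_\tau\tau(1-\phi_m(1))\to0.
\]

\item[(F5)] (Theorem 4.1 of \cite{HO}.) A tracially $\Z$-absorbing member of $\mathcal{S}$ is $\Z$-stable.
\end{enumerate}

Statement (F4) combines three results. By \cite{O}, real rank zero of $A^\omega$ implies that $A$ has uniform property $\Gamma$. (The theorem is phrased there for the ultrapower of the uniform tracial completion of $A$, which is the same algebra. For algebras of locally finite nuclear dimension it is due to Vaccaro \cite{Va}.) By Theorem 4.6 of \cite{CETW}, $\M_n$ then embeds unitally in $A^\omega\cap A'$. Such an embedding lifts to maps $\phi_m$ as above, by the central surjectivity theorem of \cite{KR} and the projectivity of the cone over $\M_n$.

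\section{Zero sets}\label{zerosec}

From here to the end of section \ref{tens} we fix $A\in\mathcal{S}$ and a simple, unital, infinite-dimensional $C^*$-algebra $B$. The letters $c$ and $c'$ always denote non-zero positive elements of the simple algebra $A\otimes B$, and $x\otimes1$ means $x\otimes1_B$. We write $x^{\oplus N}$ for the direct sum of $N$ copies of $x$.

Let $H$ be the Hilbert space of the universal representation of $A$, so that a matrix $x\in\M_{m,n}(A)$ is an operator $H^n\to H^m$. Each $\tau\in\T(A)$ extends to a normal trace on $\M_n(A'')$. We identify a closed subspace with the projection onto it.

\begin{dfs}
A \emph{zero set} is a subspace $W\subseteq H^n$ which is the kernel of a matrix over $A$. For a Cuntz class $\alpha$, write $W\leq\alpha$ if some matrix $x$ over $A$ with $[x]\leq\alpha$ is injective on $W$. Say that $W$ is
\begin{enumerate}
\item[(i)] \emph{null} if $\tau(W)=0$ for every $\tau\in\T(A)$;
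\item[(ii)] \emph{negligible} if for every $c$ there is a matrix $x$ over $A$ which is injective on $W$ and satisfies $[x\otimes1]\leq[c]$.
\end{enumerate}
\end{dfs}

Finite intersections and direct sums of zero sets are zero sets, and $W^N$ denotes the direct sum of $N$ copies of $W$. Every zero set in $H^n$ has the form $\ker w$ with $w\in\M_n(A)_+$. We then put
\[
w_\epsilon=(1-w/\epsilon)_+.
\]
This is a positive contraction with $\ker(1-w_\epsilon)=\ker w$, and it plays the part of a small neighbourhood of $\ker w$.

\begin{lms}\label{basic}
Let $W=\ker w$ with $w\in\M_n(A)_+$, and let $y\in\M_m(A)_+$.
\begin{enumerate}
\item[(i)] A matrix $x$ is injective on $W$ if and only if $x^*x+w$ is invertible.
\item[(ii)] If $W^N\leq\alpha$, then $N[w_\epsilon]\leq\alpha$ for all small $\epsilon$.
\item[(iii)] If $W\leq[y]$, then $W\leq[(y-\epsilon)_+]$ for some $\epsilon>0$, and $yz$ is injective on $W$ for some $z\in\M_{m,n}(A)$.
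\item[(iv)] If $W\cap\ker x\leq\alpha$, then $W\leq\alpha+[x]$.
\item[(v)] If $\T(A)\neq\emptyset$, $W$ is null, and $y\neq0$, then for all small $\epsilon$ there is $k\geq1$ with $k[w_\epsilon]\leq k[y]$.
\end{enumerate}
\end{lms}

\begin{proof}
A non-invertible positive element of $\M_n(A)$ has non-zero kernel in some irreducible representation, and all of these occur in $H^n$. This gives (i).

For (ii) we may replace $w$ by $w^{\oplus N}$ and assume $N=1$. If $x^*x+w\geq2\epsilon$, then $w_\epsilon x^*xw_\epsilon\geq\epsilon w_\epsilon^2$, whence $[w_\epsilon]\leq[x]$.

For (iii), let $x$ be injective on $W$ with $[x]\leq[y]$. Then $x^*x$ is a limit of elements $z^*(y-\epsilon)_+^2z$. By (i), some $(y-\epsilon)_+z$ is injective on $W$, and then so is $yz$. Statement (iv) follows by stacking matrices.

For (v), Dini's theorem shows that $\tau(w_\epsilon)\to0$ uniformly on $\T(A)$, while $\inf_\tau d_\tau(y)>0$ by simplicity. Since $d_\tau(w_{2\epsilon})\leq2\tau(w_{4\epsilon})$ and $w_\epsilon=2(w_{2\epsilon}-1/2)_+$, we may apply (F3).
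\end{proof}

The next lemma explains what is gained by tensoring with $B$.

\begin{lms}\label{tensor}
Let $c$ and $C\in\mathbb{N}$ be given.
\begin{enumerate}
\item[(i)] There is a non-zero $y\in A_+$ with $[y\otimes1]\leq[c]$.
\item[(ii)] There is $N\in\mathbb{N}$ with the following property. If $W$ is a zero set, $t$ is a matrix over $A$, and $W^N\leq C[1]+[t]$, then some $x$ which is injective on $W$ satisfies $[x\otimes1]\leq[c]+[t\otimes1]$.
\end{enumerate}
\end{lms}

\begin{proof}
Take $a$ and $b$ as in (F2). By simplicity there is $K$ with $[1_B]\leq K[b]$ and $C[1_A]\leq K[a]$. For (i), use (F1) to choose $y\neq0$ with $K[y]\leq[a]$. Then $[y\otimes1]\leq K[y\otimes b]\leq[c]$.

For (ii), choose $b'\neq0$ with $K[b']\leq[b]$, and then $N$ with $[1_B]\leq N[b']$. By Lemma \ref{basic} (ii) there is $x$, injective on $W$, with $N[x]\leq C[1_A]+[t]$. Hence
\[
[x\otimes1]\leq N[x\otimes b']\leq K[a\otimes b']+[t\otimes b']\leq[c]+[t\otimes1].\qedhere
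\]
\end{proof}

\section{A comparison result}\label{compsec}

\begin{dfs}
Let $p\in\M_n(A)$ be a positive contraction, and put $P=\overline{p\M_n(A)p}$. A zero set $W\subseteq\ker(1-p)$ is \emph{$p$-thin} if the elements $b\in P_{\sa}$ for which $W\cap\ker b$ is negligible are dense in $P_{\sa}$.
\end{dfs}

One may read this as saying that $P$ has real rank zero along $W$, up to negligible error. A zero set contained in a $p$-thin one is $p$-thin.

\begin{props}\label{compare}
Let $W$ be $p$-thin, let $y\in\M_m(A)_+$, and suppose that $k[p]\leq k[y]$ for some $k\geq1$. Then for every $c$ there is a matrix $t$ over $A$ such that
\[
W\leq[y]+[t],\qquad[t\otimes1]\leq[c].
\]
\end{props}

To see the idea, consider a map $\beta$ from $p$ to $y$ whose kernel $V$ cannot be made smaller. Every map from $V$ to $y$ should then land in the range of $\beta$. If $j$ copies of $V$ fit inside $k$ copies of $p$, they therefore fit inside $k$ copies of the range of $\beta$, and this leaves room for $k$ more. So arbitrarily many copies of $V$ fit into a fixed space, and Lemma \ref{tensor} applies. Counting arguments of this kind are familiar for refinement monoids (\cite{W}) and, as Wong sequences, for spaces of matrices (\cite{IKQS}).

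To prepare the proof, put
\[
\mathcal{Y}=\overline{y\M_{m,n}(A)},\qquad\mathcal{M}=\overline{y\M_{m,n}(A)p}.
\]
Any zero set $W\subseteq\ker(1-p)$ is the kernel of a positive element $w\in1+P$: if $W=\ker w_0$ with $w_0\geq0$, take $w=pw_0p+1-p$.

\begin{lms}\label{step}
Let $W=\ker w$ be $p$-thin, where $w\in1+P$ is positive. Let $\beta\in\mathcal{M}$, $\kappa\in\mathcal{Y}$, $0<\epsilon<1/2$, and $c$ be given. Then there are $\beta'\in\mathcal{M}$, $g\in\M_n(A)$, and a matrix $t$ with $[t\otimes1]\leq[c]$ such that
\begin{enumerate}
\item[(i)] $\|\beta'-\beta\|\leq2\sqrt{\epsilon}$ and $\kappa g\in\beta'\M_n(A)$;
\item[(ii)] $g^*(\beta^*\beta+w)g\leq2\epsilon\,g^*g$;
\item[(iii)] $g$ is injective on $W\cap\ker t\cap\ker\beta'$.
\end{enumerate}
\end{lms}

\begin{proof}
Choose $b\in P_{\sa}$ within $\epsilon/2$ of $\beta^*\beta-\epsilon p$ such that $W\cap\ker b$ is negligible. Choose $t$ injective on $W\cap\ker b$ with $[t\otimes1]\leq[c]$. Put
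\[
q=\beta^*\beta+w,\qquad\sigma=\big(1-p+(\beta^*\beta-b)/\epsilon\big)^{1/2},\qquad\rho=\sigma^{-1}q\sigma^{-1}.
\]
These are positive elements of $1+P$, and $1/2\leq\sigma^2\leq3/2$. The element
\begin{equation}\label{form}
\sigma(\rho-\epsilon)\sigma=b+w-\epsilon(1-p)
\end{equation}
agrees with $b$ on $W$.

Let $f(\lambda)=(\epsilon-\lambda)_+$. Let $h:[0,\infty)\to[0,1]$ be continuous, with $h^{-1}(1)=[0,\epsilon]$ and $h=0$ on $[2\epsilon,\infty)$. Since $f(1)=h(1)=0$, the elements
\[
F=\sigma^{-1}f(\rho)\sigma,\qquad G=\sigma^{-1}h(\rho)\sigma
\]
lie in $P$, and $GF=F$. For a small $\eta>0$ set
\[
\beta'=\beta(1-G)+\eta\kappa F\in\mathcal{M},\qquad g=F^2.
\]
Then $\beta'F=\eta\kappa g$. We also have
\begin{equation}\label{cut}
G^*\beta^*\beta G\leq G^*qG=\sigma\rho h(\rho)^2\sigma\leq3\epsilon,
\end{equation}
so (i) holds if $\eta$ is small enough. Statement (ii) follows from
\[
g^*qg=\sigma\rho f(\rho)^4\sigma\leq\epsilon\,\sigma f(\rho)^4\sigma=\epsilon\,g^*\sigma^2g.
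\]

For (iii), let $v\in W\cap\ker t\cap\ker\beta'$ satisfy $gv=0$, and put $u=\sigma v$. Then $f(\rho)u=0$, so the spectral measure of $\rho$ at $u$ is carried by $[\epsilon,\infty)$. Moreover $Fv=0$, whence $\beta v=\beta Gv$. Using $wv=0$ and (\ref{cut}), we get
\[
\langle\rho u,u\rangle=\|\beta v\|^2=\|\beta Gv\|^2\leq\langle\rho h(\rho)^2u,u\rangle.
\]
The same measure is therefore carried by $[0,\epsilon]$, and so $\rho u=\epsilon u$. By (\ref{form}) we have $bv=0$. Since $t$ is injective on $W\cap\ker b$, we conclude that $v=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Call $j\in\mathbb{N}$ \emph{attainable} if for every $c$ there are $\beta\in\mathcal{M}$ and a matrix $t$ such that
\[
[t\otimes1]\leq[c]\quad\text{and}\quad V^j\leq k[p],\quad\text{where }V=W\cap\ker t\cap\ker\beta.
\]
The number $k$ is attainable, because $p$ is injective on $W$. We show that if $j$ is attainable, then so is $j+k$.

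Given $c$, choose $c'$ with $(kj+1)[c']\leq[c]$, and take $\beta$, $t$, and $V$ for $j$ and $c'$. Since $V^j\leq k[y]$, Lemma \ref{basic} (iii) gives a $k\times j$ block matrix $\Theta$, with entries in $\mathcal{Y}$, which is injective on $V^j$. We will alter $\beta$, $t$, and $\Theta$ in $kj$ steps, keeping this property, until every entry of $\Theta$ lies in $\beta\M_n(A)$.

Suppose that the entries in some set $I$ of positions have been written as $\beta\gamma_\iota$, $\iota\in I$. Let $\kappa$ be the entry in a further position, lying in the $l^{\mathrm{th}}$ column. Write $W\cap\ker t=\ker w$ with $w\in1+P$ positive, and put $q=\beta^*\beta+w$, so that $V=\ker q$. For $\beta'\in\mathcal{M}$, let $\Theta(\beta')$ be the result of replacing each $\beta\gamma_\iota$ by $\beta'\gamma_\iota$. By Lemma \ref{basic} (i) there is $0<\delta<1$ such that
\begin{equation}\label{margin}
\Theta(\beta')^*\Theta(\beta')+q^{\oplus j}\geq\delta\qquad\text{whenever }\|\beta'-\beta\|\leq\delta.
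\end{equation}
Apply Lemma \ref{step} to $\ker w$, $\beta$, $\kappa$, $\epsilon=\delta^2/4$, and $c'$. We obtain $\beta'$, $g$, and $t'$. Put
\[
V'=W\cap\ker t\cap\ker t'\cap\ker\beta'.
\]
If $v\in V'$, then $\langle qv,v\rangle=\|(\beta-\beta')v\|^2\leq\delta^2\|v\|^2$. The same bound on $\langle qv,v\rangle$ holds for $v\in gV'$, by Lemma \ref{step} (ii). As $\delta^2<\delta$, (\ref{margin}) shows that $\Theta(\beta')$ is injective on
\[
V'\oplus\cdots\oplus gV'\oplus\cdots\oplus V',
\]
with $gV'$ in the $l^{\mathrm{th}}$ place. Multiply the $l^{\mathrm{th}}$ column of $\Theta(\beta')$ on the right by $g$. The resulting matrix has entries in $\mathcal{Y}$, and is injective on $(V')^j$ by Lemma \ref{step} (iii). Its entries in the positions of $I$, and its new entry $\kappa g$, all lie in $\beta'\M_n(A)$. We take this matrix as the new $\Theta$, replace $\beta$ by $\beta'$, and stack $t'$ onto $t$. This completes the step.

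After $kj$ steps we have $[t\otimes1]\leq[c]$ and $V^j\leq[\Theta]\leq k[\beta]$. By Lemma \ref{basic} (iii), $V^j\leq k[(\beta^*\beta-\epsilon)_+]$ for some $\epsilon>0$. Let $e=(1-\beta^*\beta/\epsilon)_+$. The elements $epe$ and $(\beta^*\beta-\epsilon)_+$ of $P$ are orthogonal, and $epe$ is the identity on $V$. Hence
\[
V^{j+k}\leq k[(\beta^*\beta-\epsilon)_+]+k[epe]\leq k[p],
\]
and $j+k$ is attainable.

To finish, let $c$ be given and choose $c'$ with $2[c']\leq[c]$. Take $N$ from Lemma \ref{tensor} (ii) for $c'$ and $C=kn$. Some $j\geq N$ is attainable, so there are $\beta$ and $t$ with $[t\otimes1]\leq[c']$ and $V^N\leq kn[1]$. There is then $x$, injective on $V$, with $[x\otimes1]\leq[c']$. By Lemma \ref{basic} (iv),
\[
W\leq[\beta]+[t]+[x]\leq[y]+[t\oplus x].\qedhere
\]
\end{proof}

\section{Zero sets in algebras of finite real rank}\label{realsec}

In this section we assume that $\T(A)\neq\emptyset$ and $\rr(A)<\infty$, and we put $s=\rr(A)+1$. We prove two propositions.

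\begin{props}\label{negligible}
Every null zero set $W\subseteq H$ is negligible.
\end{props}

\begin{props}\label{null}
Let $P$ be a hereditary subalgebra of $A$. The elements of $1+P_{\sa}$ whose kernel is null are dense in $1+P_{\sa}$.
\end{props}

We begin with a special case of the first. The elimination in its proof is modelled on Vaserstein's treatment of the stable rank of matrix rings (\cite{Vas}).

\begin{lms}\label{columns}
Let $E\subseteq H$ be a null zero set. If the columns which are injective on $E$ are dense in $\M_{s,1}(A)$, then $E$ is negligible.
\end{lms}

\begin{proof}
Write $E=\ker w$ with $w\geq0$, and let $h=w_\epsilon$ for some $\epsilon>0$. Let $\mathcal{T}_N$ be the space of $(s+N)\times N$ matrices over $A$ whose last $N$ rows have entries in $\overline{hA}$. We claim that the matrices which are injective on $E^N$ are dense in $\mathcal{T}_N$.

This is clear for $N=1$. For $N>1$, write an element of $\mathcal{T}_N$ as
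\[
\begin{pmatrix}S'&S''\\ \zeta'&\zeta''\end{pmatrix},\qquad S'\in\mathcal{T}_{N-1},\quad\zeta''\in\overline{hA}.
\]
After perturbing its first $s$ entries, we may assume that the column $S''$ is injective on $E$. The row $\lambda=((S'')^*S''+w)^{-1}(S'')^*$ then satisfies $\lambda S''u=u$ for $u\in E$. Put
\[
\mu=(h-\zeta'')\lambda,\qquad\xi=\zeta'+\mu S'.
\]
Since $S'-S''\xi\in\mathcal{T}_{N-1}$, there is by induction an arbitrarily small $\Delta\in\mathcal{T}_{N-1}$ for which $S'+\Delta-S''\xi$ is injective on $E^{N-1}$. Suppose that
\[
\begin{pmatrix}S'+\Delta&S''\\ \zeta'-\mu\Delta&\zeta''\end{pmatrix}\in\mathcal{T}_N
\]
annihilates $(v,u)\in E^{N-1}\oplus E$. Adding $\mu$ times the first equation to the second gives $\xi v+u=0$. The first equation now reads $(S'+\Delta-S''\xi)v=0$, so $v=0$ and $u=0$. This proves the claim.

Given $c$, choose $c'$ with $2[c']\leq[c]$, and take $N$ from Lemma \ref{tensor} (ii) for $c'$ and $C=s+1$. By Lemma \ref{basic} (v), applied to $E^{2N}$, we may choose $h=w_\epsilon$ and $k$ with $2Nk[h]\leq k[1]$. Put
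\[
p=h^{\oplus N}\oplus1_s\oplus h^{\oplus N},\qquad W=E^N\oplus0\oplus0,
\]
so that $k[p]\leq k[1_{s+1}]$.

Let $b$ be a self-adjoint element of the hereditary subalgebra generated by $p$. Its lower left $(s+N)\times N$ block $T$ lies in $\mathcal{T}_N$. Choose a small $\Delta\in\mathcal{T}_N$ with $T+\Delta$ injective on $E^N$. Add $\Delta h^{\oplus N}$ to this block of $b$, and its adjoint to the opposite block. The result lies in the same hereditary subalgebra and is injective on $W$. Thus $W$ is $p$-thin.

Proposition \ref{compare} now gives $E^N\leq(s+1)[1]+[t]$ with $[t\otimes1]\leq[c']$. By the choice of $N$, some $x$ which is injective on $E$ satisfies $[x\otimes1]\leq[c]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negligible}]
Write $W=\ker w$ with $w\geq0$, and put $h_j=w_{1/j}$. For any positive contraction $h$, the bounded real-linear map
\[
L_h:A_{\sa}\times A\to A_{\sa},\qquad L_h(\delta,z)=h\delta h+(1-h)z+z^*(1-h),
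\]
is surjective, since $L_h(b,b(1+h)/2)=b$. It is therefore open. As $\rr(A)=s-1$, it follows that for each choice of $j_1,\ldots,j_s$ the set of $(\delta,z)\in A_{\sa}^s\times A^s$ for which
\[
\sum_{i=1}^s L_{h_{j_i}}(\delta_i,z_i)^2
\]
is invertible is open and dense. Let $\mathcal{G}$ be the intersection of these countably many sets. Each $1-h_j$ vanishes on $W$. So if $(\delta,z)\in\mathcal{G}$, then the column $z$ is injective on
\begin{equation}\label{cuts}
W\cap\bigcap_{i=1}^s\ker(h_{j_i}\delta_ih_{j_i})
\end{equation}
for all $j_1,\ldots,j_s$.

Suppose that a zero set $W'\subseteq W$ is $h_j$-thin for every $j$. Given $c$, choose $c'$ with $2[c']\leq[c]$, a non-zero $y\in A_+$ with $[y\otimes1]\leq[c']$, and $j,k$ with $k[h_j]\leq k[y]$ (Lemmas \ref{tensor} (i) and \ref{basic} (v)). Proposition \ref{compare} gives $W'\leq[y]+[t]$ with $[t\otimes1]\leq[c']$. Hence $W'$ is negligible. Since $h_jA_{\sa}h_j$ is dense in the self-adjoint part of $\overline{h_jAh_j}$, we have shown:

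\begin{enumerate}
\item[$(*)$] if a zero set $W'\subseteq W$ is not negligible, then there are $j$ and a non-empty open set $O\subseteq A_{\sa}$ such that $W'\cap\ker(h_j\delta h_j)$ is not negligible for any $\delta\in O$.
\end{enumerate}

Now suppose that $W$ is not negligible. By the Kuratowski-Ulam theorem (8.41 of \cite{Ke}), if a subset of a product of two Polish spaces is comeagre, then so are its sections over a comeagre set of points. Using this and $(*)$, choose $j_1$ and $\delta_1$ so that $W\cap\ker(h_{j_1}\delta_1h_{j_1})$ is not negligible and the section of $\mathcal{G}$ over $\delta_1$ is comeagre. Repeat with this smaller zero set and this section. After $s$ steps, the null zero set (\ref{cuts}) is not negligible, although a comeagre set of columns $z$ is injective on it. This contradicts Lemma \ref{columns}.
\end{proof}

We turn to Proposition \ref{null}. The point of the next lemma is that a self-adjoint $l\times l$ matrix has room for the first columns of $s$ self-adjoint $L\times L$ matrices, even when $l$ is a small fraction of $L$.

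\begin{lms}\label{local}
For every $0<\eta\leq1$ there is $\gamma>0$ with the following property. Let $\tau_0\in\T(A)$ be extremal, and let $h\in A$ be a positive contraction with $\tau_0(\ker(1-h))\geq\eta$. Then $\tau_0$ has a neighbourhood $\mathcal{N}$ such that, for every $a\in A_{\sa}$, there are arbitrarily small $\delta\in A_{\sa}$ with
\[
d_\tau(a+h\delta h)\geq\gamma\qquad\text{for all }\tau\in\mathcal{N}.
\]
\end{lms}

\begin{proof}
Choose natural numbers $l$ and $L$ with $l\leq\eta L$ and $l^2\geq2sL$, and put $\gamma=1/(2sL^3)$. Regard $A$ as a subalgebra of the $\mathrm{II}_1$ factor $\mathcal{R}=\pi_{\tau_0}(A)''$, with trace norm $\|\cdot\|_2$. There is a unital copy of $\M_L$ in $\mathcal{R}$, with matrix units $e_{ij}$, such that $f=e_{11}+\cdots+e_{ll}$ satisfies $fh=f$. Put $u=1-e_{11}$.

The real-linear map $(b_i)\mapsto(b_i-ub_iu)$ on $(\M_L)_{\sa}^s$ has rank $s(2L-1)\leq l^2$, so it factors through $(f\M_Lf)_{\sa}$. Thus there are $*$-preserving linear maps $\Phi_i:\M_L\to\M_L$ and $\Psi_j:\M_L\to f\M_Lf$, $1\leq i,j\leq s$, such that $\Phi_i\Psi_i(b)=b-ubu$ and $\Phi_i\Psi_j=0$ for $i\neq j$. Diagonalising their Choi matrices, we may write
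\begin{equation}\label{kraus}
\Phi_i(b)=\sum_{\alpha=1}^{L^2}\sigma_{i\alpha}x_{i\alpha}^*bx_{i\alpha},\qquad
\Psi_j(b)=\sum_{\beta=1}^{L^2}\sigma'_{j\beta}y_{j\beta}^*by_{j\beta},
\end{equation}
where $\sigma_{i\alpha},\sigma'_{j\beta}\in\{\pm1\}$, $x_{i\alpha}\in\M_L$, and $y_{j\beta}\in\M_Lf$. A tensor in $\M_L\otimes\M_L$ is determined by the two-sided multiplication which it defines on $\M_L$. Hence
\begin{equation}\label{identity}
\sum_{\alpha,\beta}\sigma_{i\alpha}\sigma'_{j\beta}\,(y_{j\beta}x_{i\alpha})^*\otimes y_{j\beta}x_{i\alpha}=
\begin{cases}1\otimes1-u\otimes u,&i=j,\\0,&i\neq j.\end{cases}
\end{equation}

To move these data into $A$ we use the following remark. If $z\in A$ and $z_0\in\mathcal{R}$ satisfy $\|z-z_0\|_2^2<\theta^3$, then there is $z'\in A$ with
\begin{equation}\label{smallrank}
\|z-z'\|\leq\theta,\qquad d_\tau(z')<d_{\tau_0}(z_0)+\theta\quad\text{for all $\tau$ near $\tau_0$.}
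\end{equation}
Indeed, let $\chi$ be the spectral projection of $|z|$ for $[\theta,\infty)$. In $\mathcal{R}$, the projection $\pi=\chi\wedge\ker z_0$ satisfies $\theta^2\tau_0(\pi)\leq\|(z-z_0)\pi\|_2^2<\theta^3$. Hence $\tau_0(\chi)\leq d_{\tau_0}(z_0)+\tau_0(\pi)<d_{\tau_0}(z_0)+\theta$. The function $\tau\mapsto\tau(\chi)$ is upper semicontinuous, so we obtain $z'$ by replacing $|z|$ with $(|z|-\theta)_+$ in the polar decomposition of $z$.

By Kaplansky's density theorem there is a bounded sequence of unital $*$-preserving linear maps $\M_L\to A$ converging pointwise in $\|\cdot\|_2$ to the inclusion. Fix this sequence, let $\theta>0$ be small, and let $z\mapsto\hat z$ be a sufficiently late term. Since $y_{j\beta}h=y_{j\beta}$, we may apply (\ref{smallrank}) to $\hat y_{j\beta}h\hat x_{i\alpha}-\widehat{y_{j\beta}x_{i\alpha}}$ with $z_0=0$, and to $\hat u$ with $z_0=u$. We obtain elements $v_{ij\alpha\beta},u'\in A$ and a neighbourhood $\mathcal{N}$ of $\tau_0$ such that, for $\tau\in\mathcal{N}$,
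\begin{align*}
\|v_{ij\alpha\beta}-\widehat{y_{j\beta}x_{i\alpha}}\|&\leq\theta,&d_\tau(v_{ij\alpha\beta}-\hat y_{j\beta}h\hat x_{i\alpha})&<\theta,\\
\|u'-\hat u\|&\leq\theta,&d_\tau(u')&<1-1/L+\theta.
\end{align*}
Define $\Lambda:A_{\sa}^s\to A_{\sa}^s$ by
\[
\Lambda(b)_i=(u')^*b_iu'+\sum_{j,\alpha,\beta}\sigma_{i\alpha}\sigma'_{j\beta}\,v_{ij\alpha\beta}^*b_jv_{ij\alpha\beta}.
\]
By (\ref{identity}), the same formula with $\hat u$ and $\widehat{y_{j\beta}x_{i\alpha}}$ in place of $u'$ and $v_{ij\alpha\beta}$ defines the identity map. Our sequence is bounded, so $\theta$ can be chosen in advance to ensure that $\Lambda$ is invertible and that $(1+2s^2L^4)\theta\leq1/(2L)$.

Let $\hat\Phi_i$ and $\hat\Psi_j$ be the maps on $A$ given by (\ref{kraus}) with coefficients $\hat x_{i\alpha}$ and $\hat y_{j\beta}$, and let $a\in A_{\sa}$. Since $\rr(A)=s-1$, there are arbitrarily small $b\in A_{\sa}^s$ such that the column with entries $\hat\Phi_i(a)+\Lambda(b)_i$ is left invertible. Put $\delta=\sum_j\hat\Psi_j(b_j)$. Then
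\[
\hat\Phi_i(a)+\Lambda(b)_i=\hat\Phi_i(a+h\delta h)+(u')^*b_iu'+R_i,
\]
where $R_i$ is a sum of $sL^4$ terms, each with $d_\tau<2\theta$ for $\tau\in\mathcal{N}$. The column of middle terms has $u'$ as a right factor. Applying $d_\tau$ to the whole column gives
\[
1\leq sL^2\,d_\tau(a+h\delta h)+(1-1/L+\theta)+2s^2L^4\theta,
\]
and so $d_\tau(a+h\delta h)\geq\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
The function
\[
\nu(a,\tau)=\tau(\ker a)=\inf_{\epsilon>0}\tau\big((1-|a|/\epsilon)_+\big)
\]
is upper semicontinuous on $(1+P_{\sa})\times\T(A)$, and affine in $\tau$. As $\T(A)$ is compact, $\nu(a)=\max_\tau\nu(a,\tau)$ is upper semicontinuous too. By Baire's theorem it suffices to show that $\nu$ has infimum zero on every non-empty open set $O\subseteq1+P_{\sa}$. Suppose that this infimum is $\eta>0$. Take $\gamma$ from Lemma \ref{local}, and shrink $O$ so that $\eta\leq\nu<\eta+\gamma$ on $O$.

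Fix a countable family of closed subsets of $\T(A)$ which contains a neighbourhood base at each point. For $\mathcal{N}$ in this family, the set
\[
C_{\mathcal{N}}=\{a\in O:\nu(a,\tau)\geq\eta\text{ for some }\tau\in\mathcal{N}\}
\]
is closed in $O$, so its boundary in $O$ is nowhere dense. Choose $a_0\in O$ outside all of these boundaries. By Bauer's maximum principle, $\nu(a_0,\tau_0)=\nu(a_0)$ for some extremal $\tau_0$. Choose $0<\epsilon<1$ so that the spectral projection $Q$ of $a_0$ for $[-\epsilon,\epsilon]$ has $\tau_0(Q)<\eta+\gamma$. Put $h=(1-|a_0|/\epsilon)_+\in P$.

Choose from our family a neighbourhood $\mathcal{N}$ of $\tau_0$ which satisfies the conclusion of Lemma \ref{local} for $h^2$, and on which $\tau(Q)<\eta+\gamma$. Then $a_0$ belongs to $C_{\mathcal{N}}$, and hence to its interior. Lemma \ref{local}, applied to $ha_0h$, therefore gives an element $a=a_0+h\delta h\in C_{\mathcal{N}}$ with $d_\tau(hah)\geq\gamma$ for all $\tau\in\mathcal{N}$.

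On the other hand, $a$ commutes with $Q$ and agrees with $a_0$ on the range of $1-Q$, so $\ker a\leq Q$. Choose $\tau\in\mathcal{N}$ with $\nu(a,\tau)\geq\eta$. As $hah=h(Qa)h$, we find that
\[
d_\tau(hah)\leq\tau(Q)-\nu(a,\tau)<\gamma,
\]
a contradiction.
\end{proof}

\section{Tensor products}\label{tens}

\begin{proof}[Proof of Theorem \ref{main}]
By (F5) it suffices to prove the first assertion. If $\T(A)=\emptyset$, then (F3) and Lemma \ref{tensor} (ii) show that the zero set $H$ is negligible. This means that $[1_A\otimes1]\leq[c]$ for every $c$, and we may take $\psi=0$. Assume, then, that $\T(A)\neq\emptyset$.

We first check that $A^\omega$ has real rank zero. (This route to uniform property $\Gamma$ is also taken in \cite{Va}, \cite{KT}, and \cite{Fu}.) By Proposition \ref{null} with $P=A$, a self-adjoint $a\in A^\omega$ is represented by self-adjoint elements $a_m$ with null kernels. Let $g_\epsilon(\lambda)=\max\{-1,\min\{\lambda/\epsilon,1\}\}$. By Dini's theorem there are $\epsilon_m>0$ with
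\[
\sup_\tau\tau\big(1-g_{\epsilon_m}(a_m)^2\big)<1/m.
\]
The sequence $(g_{\epsilon_m}(a_m))$ defines a self-adjoint unitary $u\in A^\omega$ with $ua=au\geq0$. Then $(a+\epsilon u)^2\geq\epsilon^2$, so $a$ is a limit of invertible self-adjoint elements.

Fix $n$, and take $\phi_m:\M_n\to A$ from (F4). Using the functional calculus for order zero maps, put $\psi_m=g(\phi_m)$, where $g(\lambda)=\min\{2\lambda,1\}$. The maps $x\mapsto\psi_m(x)\otimes1$ are c.p.c.\ of order zero, and asymptotically central in $A\otimes B$. It remains to show that, given $c$, we have $[(1-\psi_m(1))\otimes1]\leq[c]$ for all large $m$.

Choose $c'$ with $2[c']\leq[c]$, and a non-zero $y\in A_+$ with $[y\otimes1]\leq[c']$. Put
\[
e=1-\phi_m(1),\qquad p=\min\{(4e-1)_+,1\},\qquad W=\ker(1-p).
\]
For large $m$ we have $d_\tau((e-1/8)_+)\leq8\tau(e)<d_\tau(y)$ for all $\tau$. By (F3), $k[p]=k[(e-1/4)_+]\leq k[y]$ for some $k$.

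Let $P=\overline{pAp}$. By Proposition \ref{null}, the kernel of $1-p+b$ is null for a dense set of $b\in P_{\sa}$. This kernel contains $W\cap\ker b$, which is therefore negligible by Proposition \ref{negligible}. Thus $W$ is $p$-thin, and Proposition \ref{compare} gives $W\leq[y]+[t]$ with $[t\otimes1]\leq[c']$.

Finally, put $w=1-p$. Each $w_\epsilon$ acts as a unit on $1-\psi_m(1)=(2e-1)_+$. Lemma \ref{basic} (ii) now yields $[1-\psi_m(1)]\leq[y]+[t]$, whence
\[
[(1-\psi_m(1))\otimes1]\leq2[c']\leq[c].\qedhere
\]
\end{proof}

The unit of $A$ cannot simply be omitted from Theorem \ref{main}. For any $A\in\mathcal{S}$ the algebra $A\otimes\mathcal{K}$ has stable rank at most two (\cite{Ri}) and real rank at most one (\cite{BE}), yet it has the same growth rank as $A$ (Theorem 2.1 of \cite{To}).

\section{A range result}\label{rangesec}

\begin{thms}\label{range}
Let $A$ range over $\mathcal{S}$.
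\begin{enumerate}
\item[(i)] The pairs $(\gr(A),\rr(A))$ which occur are exactly
\[
(1,0),\quad(1,1),\quad(2,k)\ \text{for }0\leq k\leq\infty,\quad(g,\infty)\ \text{for }3\leq g\leq\infty.
\]
\item[(ii)] The pairs $(\gr(A),\sr(A))$ which occur are exactly
\[
(1,1),\quad(1,\infty),\quad(2,k)\ \text{for }1\leq k\leq\infty,\quad(g,\infty)\ \text{for }3\leq g\leq\infty.
\]
\item[(iii)] For all $1\leq n<\infty$ and $1\leq k\leq\infty$ there is an approximately homogeneous (AH) algebra $A\in\mathcal{S}$ with
\[
\gr(A)=n+1,\qquad\rr(A^{\otimes n})=k,\qquad\sr(A^{\otimes n})=k+1.
\]
\end{enumerate}
\end{thms}

The algebras in (iii) are variants of those of Villadsen (\cite{V}), with dimensions adapted to the $n^{\mathrm{th}}$ tensor power as in \cite{To}. The Euler class computation is of the kind used in \cite{R2}, and the dimension count for the real rank is that of \cite{BE}. We need one standard fact from obstruction theory.

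\begin{lms}\label{euler}
Let $G$ be a complex vector bundle with non-zero Euler class over a closed manifold $Z$. Let $(\sigma,\sigma')$ be a continuous section of $\mathbb{R}^q\oplus G$ over $[-1,1]^q\times Z$ such that $|\sigma_j(t,z)-t_j|<1$ for all $j$, $t$, and $z$. Then $(\sigma,\sigma')$ has a zero.
\end{lms}

\begin{proof}
Over $\partial[-1,1]^q\times Z$, the straight-line homotopy from $(\sigma,\sigma')$ to $(t,0)$ never vanishes. The relative Euler class of $(\sigma,\sigma')$ is therefore the cross product of a generator of $H^q([-1,1]^q,\partial[-1,1]^q)$ with $e(G)$. This is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
We begin with (iii) for finite $k$. Put
\[
m=2^n,\qquad\kappa=m(k-1)+1<mk.
\]
Let $X_0=[-1,1]^{2mk}$, let $E_0$ be the trivial line bundle $\theta$, and let $d_0=\mu_0=1$. Suppose that $X_{i-1}$, and a bundle $E_{i-1}$ of rank $d_{i-1}$ over it, have been defined. Choose a finite set $F_i\subseteq X_{i-1}$ whose cardinality is a multiple of $n!$ and whose image in each $X_j$, $j<i$, is $1/i$-dense. Set
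\[
\mu_i=|F_i|d_{i-1},\qquad d_i=d_{i-1}+\mu_i,\qquad N_i=\kappa(d_i^n-d_{i-1}^n)/n,
\]
and $X_i=X_{i-1}\times\mathbb{CP}^{N_i}$. Let $L_i$ be the hyperplane line bundle on the last factor. Suppressing pullbacks, put
\[
E_i=E_{i-1}\oplus\bigoplus_{x\in F_i}(E_{i-1})_x\otimes L_i\cong\theta\oplus L_1^{\oplus\mu_1}\oplus\cdots\oplus L_i^{\oplus\mu_i}.
\]
Let $C_i$ be the algebra of continuous endomorphisms of $E_i$, and embed $C_{i-1}$ unitally in $C_i$ by
\[
f\mapsto f\oplus\bigoplus_{x\in F_i}f(x)\otimes1_{L_i}.
\]
By the choice of the $F_i$, each non-zero element of $C_j$ is nowhere zero at some later stage. The limit $C$ is therefore simple, and $A=\M_2(C)$ is an AH algebra in $\mathcal{S}$.

The algebra $A^{\otimes n}$ is the limit of the endomorphism algebras $D_i$ of the bundles $\mathcal{E}_i^{\oplus m}$ over $X_i^n$, where $\mathcal{E}_i$ is the $n^{\mathrm{th}}$ external tensor power of $E_i$. Write
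\[
X_i^n=X_0^n\times Z_i,\qquad\mathcal{E}_i=\theta\oplus G_i.
\]
Here $Z_i$ is a product of projective spaces, of complex dimension $\kappa(d_i^n-1)$, and $G_i$ is pulled back from $Z_i$.

\medskip\noindent\emph{Upper bounds.}
The bundle $\mathcal{E}_i^{\oplus m}$ has rank $R=md_i^n$. Since $\kappa<mk$, for large $i$ we have
\[
\dim X_i^n=2mkn+2\kappa(d_i^n-1)\leq k(2R-1).
\]
Vanishing on a given line imposes $2R-1$ real linear conditions on a self-adjoint $R\times R$ matrix, and the lines form a manifold of real dimension $2R-2$. The $(k+1)$-tuples of self-adjoint matrices with a common kernel thus form the smooth image of a manifold whose dimension falls short of that of the space of all tuples by
\[
(k+1)(2R-1)-(2R-2)=k(2R-1)+1.
\]
For arbitrary matrices the corresponding number is $2kR+2$. Both exceed $\dim X_i^n$, so by transversality a generic smooth $(k+1)$-tuple of either kind in $D_i$ has no common kernel at any point. Passing to the limit, we get $\rr(A^{\otimes n})\leq k$ and $\sr(A^{\otimes n})\leq k+1$.

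\medskip\noindent\emph{An Euler class.}
Let $x_{j,l}$ be the first Chern class of $L_j$ on the $l^{\mathrm{th}}$ factor of $X_i^n$, with $x_{0,l}=0$. For $J=(j_1,\ldots,j_n)\in\{0,\ldots,i\}^n$ put $\mu_J=\mu_{j_1}\cdots\mu_{j_n}$. Then
\[
e(G_i^{\oplus\kappa})=\prod_{J\neq0}(x_{j_1,1}+\cdots+x_{j_n,n})^{\kappa\mu_J},
\]
a polynomial with non-negative coefficients. For each $J\neq0$, share the $\kappa\mu_J$ factors equally among those $l$ for which $j_l=\max J$. This is possible because $n!$ divides $\mu_J$. In the monomial so selected, the exponent of $x_{j,l}$ is independent of $l$, by symmetry. The sum of these exponents over $l$ is
\[
\kappa\sum_{\max J=j}\mu_J=\kappa(d_j^n-d_{j-1}^n)=nN_j.
\]
The monomial is therefore $\prod_{j\geq1,\,l}x_{j,l}^{N_j}$, which generates the top cohomology of $Z_i$. Hence $e(G_i^{\oplus\kappa})\neq0$.

\medskip\noindent\emph{Lower bounds.}
Choose functions $t_1,\ldots,t_k$ and $\zeta_{jl}$ ($1\leq j<k$, $2\leq l\leq m$) on the cube $X_0^n$ as follows. Each $\zeta_{jl}$ is a complex co-ordinate, formed from two real ones. Each $t_j$ is a real co-ordinate when we treat the real rank, and a complex co-ordinate when we treat the stable rank. No real co-ordinate is used twice; at most $2mk$ are needed. In $D_0=\M_m(\mathrm{C}(X_0^n))$ put
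\[
b_j=t_je_{11}+\sum_{l=2}^m(\zeta_{jl}e_{l1}+\overline{\zeta_{jl}}e_{1l})\quad(j<k),\qquad b_k=t_ke_{11}+(1-e_{11}).
\]
The image of $b_j$ in $D_i$ acts on $\theta^{\oplus m}$ by the same matrix, and the image of $e_{11}$ is the projection $e$ onto the first summand of $\mathcal{E}_i^{\oplus m}$.

Let $b_j'\in D_i$ be within $\epsilon$ of $b_j$, and self-adjoint in the case of the real rank. We claim that if $\epsilon$ is small enough, independently of $i$, then $\sum(b_j')^*b_j'$ is not invertible. Let $\xi$ be the unit section of $\theta$ in the first summand, and put
\[
v=\xi-\big((1-e)b_k'(1-e)\big)^{-1}(1-e)b_k'\xi,
\]
the inverse being taken in the corner. Then
\[
ev=\xi,\qquad(1-e)b_k'v=0,\qquad\|v-\xi\|\leq\epsilon/(1-\epsilon).
\]
Consider the following sections:
\begin{enumerate}
\item[(a)] the functions $\langle b_j'v,v\rangle$ for $j\leq k$, which are close to $t_j$, and real in the self-adjoint case;
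\item[(b)] the $\theta$-component of $b_j'v$ in the $l^{\mathrm{th}}$ summand, for $j<k$ and $l\geq2$, which is close to $\zeta_{jl}$;
\item[(c)] the $m$ components of $b_j'v$ in $G_i$ for each $j<k$, and the $G_i$-component of $eb_k'v$.
\end{enumerate}
Those in (c) form a section of $G_i^{\oplus\kappa}$. Setting the unused co-ordinates of the cube equal to zero, we may apply Lemma \ref{euler} to find a point at which all of these sections vanish. At this point each $b_j'v$ is a multiple of $\xi$, by (b) and (c). Since $\langle\xi,v\rangle=1$, (a) gives $b_j'v=0$ for all $j$. This proves the claim.

An element of $D_i$ which is invertible in $A^{\otimes n}$ is invertible in $D_i$. It follows that $\rr(A^{\otimes n})=k$ and $\sr(A^{\otimes n})=k+1$. This stable rank is neither one nor infinite, so $A^{\otimes n}$ is not $\Z$-stable, and nor is any lower power. Corollary \ref{withinone} gives $\gr(A)=n+1$.

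\medskip\noindent\emph{The remaining cases.}
For $k=\infty$ in (iii), use the above to choose an AH algebra $A_0\in\mathcal{S}$ of growth rank $2n+2$, and put $A=A_0\otimes A_0$. Then $\gr(A)=n+1$. By Corollary \ref{withinone}, $A^{\otimes n}=A_0^{\otimes2n}$ has infinite real rank, and hence infinite stable rank.

In (i) and (ii), the restrictions for growth rank one were recalled in section \ref{statement}. Those for growth rank at least three follow from Corollary \ref{withinone} and the inequality $\rr\leq2\,\sr-1$. The listed pairs with growth rank one are realised by a UHF algebra, $\Z$, and $\mathcal{O}_\infty$.

Theorem A of \cite{AGL} provides an algebra in $\mathcal{S}$ with real rank zero and stable rank one whose $\mathrm{K}_0$-group is not weakly unperforated. It is not $\Z$-stable (\cite{GJS}), so its growth rank is two. All other pairs with growth rank two come from (iii) with $n=1$. Finally, (iii) provides every finite growth rank $g\geq3$, and the unital AH algebra of infinite growth rank in Theorem 4.1 of \cite{To} provides $g=\infty$.
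\end{proof}

One question about the higher tensor powers remains. Theorem \ref{range} (iii) omits real rank zero and stable rank one. Both occur when $n=1$, by \cite{AGL}. We do not know whether, for $n\geq2$ and $A\in\mathcal{S}$, the algebra $A^{\otimes n}$ can have either property without being $\Z$-stable.

\end{document}
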